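# Chaos in the incompressible Euler equations in Euclidean domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced incompressible Euler equations in an explicit bounded analytic domain of $\mathbb R^4$ have a horseshoe of global $C^\infty$ solutions. In particular, they have a compact invariant set of positive topological entropy. The same holds in every even dimension $d\ge4$, and in a solid torus of $\mathbb R^3$ for a heavy fluid with density arbitrarily close to a constant.

## 1. Introduction

Consider the Euler equations
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u\cdot n=0\ \text{ on }\partial\Omega \tag{1}$$
as a dynamical system on the space of velocity fields. We ask which recurrent dynamics this system contains.

**Known results.** On flat tori, Crouseilles–Faou [CF] and Enciso–Peralta-Salas–Torres de Lizaur [EPT] constructed smooth quasi-periodic solutions, and Franzoi–Montalto [FM] constructed almost periodic ones. There are also quasi-periodic vortex patches [BHM] and periodically leapfrogging rings [GHH]. All of these have zero entropy. The classical linear flows in an ellipsoid reduce to the free rigid body, which is integrable.

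Chaos is known when the Riemannian metric may be chosen. Building on Tao [T], Torres de Lizaur [TL] embedded a dense set of finite-dimensional flows in the Euler equations on curved manifolds of high dimension, and obtained a horseshoe on a manifold of dimension 21. In flat space, Cadiot [C] recently gave a computer-assisted proof of chaos for the forced, viscous Navier–Stokes equations. In the Boussinesq approximation, the heavy top is an exact subsystem [D]. Steady Euler flows can have chaotic particle paths [BFP], but these flows are fixed points of (1).

To my knowledge, no compact invariant set of smooth solutions with positive entropy was known for (1) with the Euclidean metric, in any domain or dimension. We construct one.

A **smooth horseshoe** is a compact set $\mathscr K\subset C^\infty(\overline\Omega)$ of initial data with two properties:

- The solutions starting in $\mathscr K$ exist for all $t\in\mathbb R$ and stay in $\mathscr K$.
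- The flow on $\mathscr K$ is conjugate, by a time-preserving homeomorphism, to the suspension of the full shift on $\{0,1\}^{\mathbb Z}$ under a positive continuous roof function.

**Theorem 1.** *Let $n_1,n_2\ge1$. For every sufficiently small $\varepsilon>0$ and every $L\ge L_0(\varepsilon)$, the equations (1) in*
$$\Omega=\Big\{(x',x'')\in\mathbb C^{n_1}\times\mathbb C^{n_2}:\ \frac{(|x'|-L)^2}{1+\varepsilon}+\frac{(|x''|-L)^2}{1-\varepsilon}<1\Big\}$$
*have a smooth horseshoe. They also have a smooth nonstationary solution that converges to one steady state as $t\to\pm\infty$, exponentially in every $C^k$ norm.*

**Theorem 2.** *Let $g>0$. For every sufficiently small $\varepsilon>0$ and every $L\ge L_0(\varepsilon)$, the same conclusions hold for the pair $(\rho,u)$ in the system*
$$\rho(\partial_tu+u\cdot\nabla u)+\nabla p=-g\rho e_3,\quad \partial_t\rho+u\cdot\nabla\rho=0,\quad \operatorname{div}u=0,\quad u\cdot n|_{\partial\Omega}=0,$$
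*posed in the solid torus*
$$\Omega=\Big\{x\in\mathbb R^3:\ \frac{(\sqrt{x_1^2+x_2^2}-L)^2}{1+\varepsilon}+\frac{x_3^2}{1-\varepsilon}<1\Big\}.$$
*The solutions have $\rho=1+O(L^{-2})$.*

Thus the flow on $\mathscr K$ has positive topological entropy, a dense orbit, dense periodic orbits and sensitive dependence on initial data. Since $\mathscr K$ is compact in $C^\infty$, these statements also hold for the $L^2$ distance. Our solutions are rotationally symmetric. The method does not cover homogeneous fluids in dimensions 2 and 3, or flat tori.

**Method.** As $L\to\infty$, the symmetric equations become a planar fluid driven by a transported vector, a generalized Boussinesq system in the sense of Brenier [B]. In an ellipse this system contains a pendulum. The proof has four steps.

1. In a disc, the pendulum's homoclinic orbit is infinitely degenerate. We perturb the disc and the swirl profile together so that the first-order effect cancels. The second-order effect has a sign, and makes the orbit nondegenerate in all remaining directions (§3).
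2. The $1/L$ correction gives the orbit a small tail that decays more slowly than the pendulum's (§4).
3. The two tails compete, so one energy level admits two different passage times near the steady state. These can be chosen independently at each passage (§5).
4. Relabelling of particles gives uniform $C^\infty$ bounds (§6).

We use the Lagrangian ODE of Ebin–Marsden [EM], which was applied to local unstable manifolds in [LZ, LWZ]. Steps 2 and 3 draw on ideas from finite-dimensional dynamics: the orbit flip [SJA], Lin's method [L] and the anti-integrable limit [AA]. We prove the versions we need.

## 2. Reduction to an ODE

Let $B$ be the closed unit disc, $J$ the rotation by $\pi/2$, and $R(\theta)=e^{\theta J}$. Put
$$\delta=1/L,\qquad \varepsilon=35\sigma,\qquad \kappa=13\sigma,$$
$$A=\operatorname{diag}(1+\varepsilon,1-\varepsilon),\quad G=A^{1/2},\quad K=-\operatorname{diag}(1-\kappa,1+\kappa).$$
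On the ellipse $E=GB$ define $f_j(b)=2+K_{jj}b_j/A_{jj}$. For small $\sigma$ we have $f_j>0$. The field $f=(f_1,f_2)$ is a gradient, and $Gf(Ga)=Ka+\text{const}$.

### 2.1. Symmetric flows

For Theorem 1, write $(r_1,r_2)=(|x'|,|x''|)=(L+X_1,L+X_2)$ and
$$u=\Big(\big(\tfrac{v_1}{r_1}+i\tfrac{\Gamma_1}{r_1^2}\big)x',\ \big(\tfrac{v_2}{r_2}+i\tfrac{\Gamma_2}{r_2^2}\big)x''\Big),$$
where $v,\Gamma$ depend on $t$ and $X\in E$. With $D_t=\partial_t+v\cdot\nabla_X$, equation (1) becomes
$$D_t\Gamma_j=0,\qquad D_tv_j+\partial_jp=\Gamma_j^2/r_j^3,\qquad \operatorname{div}(wv)=0,$$
with $v$ tangent to $\partial E$. Here $w=(1+\delta X_1)^{k_1}(1+\delta X_2)^{k_2}$ and $k_j=2n_j-1$. To the particle with label $b\in E$ we assign $\Gamma_j=((L+b_j)^3f_j(b))^{1/2}$. We set $\rho=1$ and $\nu=(1,1)$.

For Theorem 2, rescale time so that $g=\delta^{-2}$. Take axisymmetric flows, with cylindrical radius $r=L+X_1$ and $x_3=X_2$. The density and the angular momentum $\Gamma=ru_\varphi$ are transported, and the meridional velocity satisfies
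$$\rho D_tv+\nabla p=(\rho\Gamma^2/r^3,\,-\delta^{-2}\rho).$$
We assign $\rho=1-\delta^2f_2(b)$ and $\rho\Gamma^2=(L+b_1)^3f_1(b)$, with $\Gamma>0$. We set $k=\nu=(1,0)$.

In both cases we seek diffeomorphisms $X(t,\cdot)$ of $E$ that preserve $w\,dX$ and satisfy, for some pressure,
$$\rho(b)\ddot X_j+\partial_jp(t,X)=f_j(b)\Big(\frac{1+\delta b_j}{1+\delta X_j}\Big)^{3\nu_j}=:\partial_{X_j}U(b,X). \tag{2}$$
We normalize $U(b,b)=0$. The identity map is an equilibrium for every $\delta$.

For small $\delta>0$, the function $(L+b_j)^3f_j(b)$ is strictly decreasing in $b_j$. Hence the two transported quantities determine $b$, and **the Eulerian state determines $(X,\dot X)$**.

### 2.2. A fixed phase space

Let $V(y)=\frac12(1-|y|^2)Gk$, so that $\operatorname{div}V=-k\cdot Gy$. The diffeomorphism $G(\mathrm{id}+\delta V):B\to E$ pulls $w\,dX$ back to $\det G\,(1+O(\delta^2))\,dy$. Moser's argument corrects it to a diffeomorphism
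$$\Phi_\delta=G\big(\mathrm{id}+\delta V+O(\delta^2)\big),$$
smooth in $\delta$, that pulls $w\,dX$ back to a constant multiple of area.

Write $b=\Phi_\delta(a)$ and $X=\Phi_\delta(Y)$. Then (2) is the Euler–Lagrange equation of
$$\mathcal A_\delta(Y,\dot Y)=\int_B\big(\tfrac12\rho|\dot X|^2+U(b,X)\big)\,da$$
on area-preserving diffeomorphisms $Y$ of $B$. It is equivalent to
$$d(W\cdot dY)=0,\qquad W=D\Phi_\delta(Y)^T(\rho\ddot X-\nabla_XU), \tag{3}$$
where $d$ is the exterior derivative in $a$. The vector $W$ is a smooth function of $(\delta,a,Y,\dot Y,\ddot Y)$ and is affine in $\ddot Y$. At $\delta=0$ it equals $A\ddot Y-Ka$ up to a constant.

Let $\mathcal H=H^1_0(B)$, with $\langle\chi,\chi'\rangle=\int\nabla\chi\cdot\nabla\chi'$, and let $\mathcal X=H^5\cap\mathcal H$. Put $\chi_0=(|a|^2-1)/2$. A subscript $\perp$ denotes the orthogonal complement of $\chi_0$.

Near the identity, the area-preserving diffeomorphisms form a submanifold of $H^4(B;\mathbb R^2)$ with tangent space $J\nabla\mathcal X$ [EM]. This submanifold is analytic, by the implicit function theorem applied to the polynomial equations $\det\nabla Y=\text{const}$ and $|Y|^2=1$ on $\partial B$.

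In complex notation, put $\theta(Y)=\arg\int_BY\bar a\,da$. Parametrize the slice $\theta=0$ by $\eta(\chi)$, for small $\chi\in\mathcal X_\perp$, with $\eta(0)=\mathrm{id}$ and $D\eta(0)=J\nabla$. Near the circle of rotations we use the coordinates
$$Y=R(\theta)\eta(\chi),\qquad q=\theta\chi_0+\chi\in\mathcal X .$$

The expression $d(W\cdot dY)=\sum dW_i\wedge dY_i\in H^3$ is a smooth function of $(\delta,q,\dot q,\ddot q)$, affine in $\ddot q$. When $\delta=0$ and $\chi=0$, its linear part is $\ddot q\mapsto\operatorname{curl}(R^TAR\,J\nabla\ddot q)$. This is an elliptic Dirichlet isomorphism $\mathcal X\to H^3$. So for small $\delta$ and $\chi$, equation (3) is a smooth ODE
$$\dot z=F_\delta(z),\qquad z=(q,\dot q)\in\mathcal Z=\mathcal X\times\mathcal X. \tag{4}$$

After shrinking the chart, each derivative of $F$ is bounded where $\dot q$ is bounded. The equation is invariant under translation by $z_\infty=(2\pi\chi_0,0)$, which does not change $Y$. It conserves a smooth energy $\mathcal E_\delta$, and we may normalize so that
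$$F_\delta(0)=0,\qquad \mathcal E_\delta(0)=0,\qquad D\mathcal E_\delta(0)=0.$$
We regard the coordinate $\theta$ as a linear functional on $\mathcal Z$.

## 3. A nondegenerate homoclinic orbit at $\delta=0$

### 3.1. Two operators on the disc

For $\xi=J\nabla\chi$, define self-adjoint contractions $C,S$ on $\mathcal H$ by
$$\langle C\chi,\chi\rangle=\int(\xi_1^2-\xi_2^2),\qquad \langle S\chi,\chi\rangle=\int2\xi_1\xi_2 .$$
Equivalently, $\Delta C=\partial_2^2-\partial_1^2$ and $\Delta S=-2\partial_1\partial_2$. Both operators are therefore bounded on $\mathcal X$.

**Lemma 3.** *We have $C\chi_0=S\chi_0=0$, and $C^2+S^2\ge\frac12$ on $\mathcal H_\perp$. The plane $\mathcal H_1$ spanned by*
$$\chi_1=a_2(1-|a|^2),\qquad \chi_2=a_1(1-|a|^2)$$
*is invariant under $C$ and $S$. On it, $C^2=S^2=\frac14$, $C\chi_1=\frac12\chi_1$ and $C\chi_2=-\frac12\chi_2$. The spectrum of $C$ on $\mathcal X$ lies in $[-1,1]$.*

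*Proof.* Complexify, and let $\phi_{jl}=\partial^j\bar\partial^l(1-|a|^2)^{j+l+1}\in\mathcal H$. Integration by parts shows that $\phi_{jl}$ is $L^2$-orthogonal to polynomials of degree less than $j+l$. Also, $\Delta\phi_{jl}$ has degree $j+l$ and angular frequency $l-j$. So the $\phi_{jl}$ are orthogonal in $\mathcal H$. By a dimension count their Laplacians span all polynomials, so they are complete.

We have $\bar\partial\phi_{jl}=\partial\phi_{j-1,l+1}$, and $\|\partial\phi\|_{L^2}=\|\bar\partial\phi\|_{L^2}$ on $\mathcal H$. Hence $\|\phi_{jl}\|$ depends only on $j+l$. From $\Delta(C+iS)=-4\bar\partial^2$ we get
$$(C+iS)\phi_{jl}=-\phi_{j-1,l+1},\qquad (C-iS)\phi_{jl}=-\phi_{j+1,l-1},$$
where terms with a negative index are zero. Thus $C^2+S^2$ is diagonal, with entries $\frac12(\mathbf 1_{j>0}+\mathbf 1_{l>0})$. The case $j+l=1$ gives the claims about $\mathcal H_1$.

If $c\in\mathbb C\setminus[-1,1]$, then $\Delta(C-c)$ is strongly elliptic and coercive after multiplication by a complex constant. So $C-c$ is invertible on $\mathcal X$. ∎

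### 3.2. The linearized equation

Let $\delta=0$, and insert $Y=R(\theta(t))(a+\xi)$ in (3), where $\xi=J\nabla q$ is an infinitesimal variation. Put $\Pi=R^TA\ddot R-R^TK$.

Modulo exact forms, the term of order zero in $W\cdot dY$ is $\Pi a\cdot da$. It is closed exactly when $\Pi$ is symmetric. Since $\operatorname{tr}(J^T\Pi)=2\ddot\theta-2\sin\theta$, this is the pendulum equation $\ddot\theta=\sin\theta$. We take
$$\theta_*(t)=4\arctan e^t,\qquad \omega=\dot\theta_*=2\operatorname{sech}t,\qquad \gamma_0=(\theta_*\chi_0,\omega\chi_0).$$
The orbit $\gamma_0$ of (4) joins $0$ to $z_\infty$.

The term of order one is
$$\Pi a\cdot d\xi+(R^TA\ddot R\,\xi+2R^TA\dot R\,\dot\xi+R^TAR\,\ddot\xi)\cdot da.$$
Modulo exact forms, $\Pi a\cdot d\xi=-\Pi\xi\cdot da$. Moreover, an antisymmetric matrix maps $J\nabla q$ to a gradient. So this term reduces to
$$\big(\partial_t(R^TAR\,\dot\xi)+\operatorname{sym}(R^TK)\,\xi\big)\cdot da. \tag{5}$$
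Pairing with divergence-free test fields, we find that the second variation of the action along $\gamma_0$ is the operator
$$\mathcal L=Q+\sigma(P_1C-P_2S),\qquad Q=-\partial_t^2+\cos\theta_*, \tag{6}$$
where
$$P_1=-35\,\partial_t(\cos2\theta_*\,\partial_t)-13\cos\theta_*,\qquad P_2=-35\,\partial_t(\sin2\theta_*\,\partial_t)-13\sin\theta_* .$$

At $\sigma=0$ the kernel of $\mathcal L$ is the infinite-dimensional space $\omega\otimes\mathcal H$. The next lemma removes this degeneracy. It is the reason for the ratio $35:13$.

**Lemma 4.** *There are constants $\sigma_0,m_1,m_2>0$ with the following property. Let $C,S$ be any self-adjoint contractions on a Hilbert space $\mathcal K$ with $C^2+S^2\ge\frac12$. For $0<\sigma<\sigma_0$, the operator (6) is an isomorphism $H^1(\mathbb R;\mathcal K)\to H^{-1}(\mathbb R;\mathcal K)$, and*
$$\sigma^2\mathcal L^{-1}h=-\omega\,(m_1C^2+m_2S^2)^{-1}\!\int\omega h\,dt+O(\sigma\|h\|_{H^{-1}}). \tag{7}$$

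*Proof.* The operator $Q=-\partial_t^2+1-2\operatorname{sech}^2t$ has essential spectrum $[1,\infty)$ and the positive zero mode $\omega$. It is therefore $H^1$-coercive on $\omega^\perp$.

With $s=\tanh t$ we have $\cos\theta_*=2s^2-1$, $\ \omega^2dt=4\,ds$ and $\dot\omega^2dt=4s^2\,ds$. Hence
$$\int\cos\theta_*\,\omega^2\,dt=-\frac83,\qquad \int\cos2\theta_*\,\dot\omega^2\,dt=4\int_{-1}^1s^2(1-8s^2+8s^4)\,ds=-\frac{104}{105}.$$
It follows that
$$\int\omega P_1\omega\,dt=-35\cdot\tfrac{104}{105}+13\cdot\tfrac83=0.$$
The function $P_1\omega$ is even and $P_2\omega$ is odd, so also $\int\omega P_2\omega\,dt=0$. Neither function is zero: as $t\to-\infty$ we have $P_1\omega\sim-48\,\omega$ and $P_2\omega\sim-153\,\omega^2$. Thus
$$m_i:=\int P_i\omega\;Q^{-1}P_i\omega\,dt>0,\qquad \int P_1\omega\;Q^{-1}P_2\omega\,dt=0,$$
where the last identity follows from parity.

Put $P=P_1C-P_2S$, and split functions into $\omega\otimes\mathcal K$ and $\omega^\perp\otimes\mathcal K$. Then
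$$\mathcal L=\begin{pmatrix}0&\sigma P_{01}\\ \sigma P_{10}&Q+\sigma P_{11}\end{pmatrix}.$$
The lower right block is invertible for small $\sigma$. Its Schur complement is
$$-\sigma^2P_{01}(Q+\sigma P_{11})^{-1}P_{10}=-\sigma^2\big(m_1C^2+m_2S^2+O(\sigma)\big).$$
This is invertible because $m_1C^2+m_2S^2\ge\frac12\min(m_1,m_2)$. Block elimination gives (7). ∎

Lemma 4 applies to $\mathcal K=\mathcal H_\perp$. It also applies to the scalars $(C,S)=(\xi_1^2-\xi_2^2,\,2\xi_1\xi_2)$, for any unit vector $\xi\in\mathbb R^2$. We call the resulting scalar operator $\mathcal L_\xi$.

**Lemma 5.** *For $0<\sigma<\sigma_0$, the operator $\mathcal L:H^1(\mathbb R;\mathcal X_\perp)\to H^{-1}(\mathbb R;\mathcal X_\perp)$ is an isomorphism.*

*Proof.* Let $h\in H^{-1}(\mathbb R;\mathcal X_\perp)$ and $q=\mathcal L^{-1}h\in H^1(\mathbb R;\mathcal H_\perp)$. Regard $q$ as a function on $B$ with values in $H^1(\mathbb R)$. We must show that it is of class $H^5$.

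The equation $\Delta\mathcal Lq=\Delta h$ is a second-order PDE in $a$ with constant operator coefficients and right side in $H^3(B;H^{-1}(\mathbb R))$. Up to sign, its symbol at a unit vector $n$ is the invertible operator $\mathcal L_{Jn}$. Cutoffs and Plancherel's theorem give interior $H^5$ regularity.

Use polar coordinates $(r,\varphi)$. Conjugation by a rotation of $B$ rotates the pair $(C,S)$ by twice the angle. So the conjugates of $\mathcal L$, and their inverses, depend smoothly on the angle in operator norm. The rotations of $h$ form a $C^4$ curve in $H^{-1}(\mathbb R;\mathcal H)$. Hence $\partial_\varphi^jq$ is of class $H^1(B)$ for $j\le4$.

On $r\ge\frac12$, the coefficient of $\partial_r^2q$ in the PDE is the invertible operator $\mathcal L_{Ja/r}$. Solve for $\partial_r^2q$ and induct on the number of radial derivatives. This puts all derivatives of order at most five in $L^2$. ∎

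### 3.3. Consequences for the ODE

Write $\mathcal L=-\partial_tM\partial_t+M_0$, where $M=I+O(\sigma)$ is invertible on $\mathcal X$. The system $\dot r-DF_0(\gamma_0)r=(h_1,h_2)$ for $r=(r_1,r_2)$ is equivalent to
$$r_2=\dot r_1-h_1,\qquad \mathcal Lr_1=-Mh_2-\partial_t(Mh_1).$$
By Lemma 5, $\partial_t-DF_0(\gamma_0)$ is an isomorphism $H^1\to L^2$ on the $\perp$ components. On the $\chi_0$ component $\mathcal L$ equals $Q$, whose kernel and cokernel are spanned by $\omega$.

Fix $N(t)=(0,N_0(t)\chi_0)$, where $N_0\ge0$ is a nonzero smooth function supported in $[-1,1]$. Then
$$(r,\mu)\mapsto\big(\dot r-DF_0(\gamma_0)r-\mu N,\ \theta(r(0))\big) \tag{8}$$
is an isomorphism $H^1(\mathbb R;\mathcal Z)\times\mathbb R\to L^2(\mathbb R;\mathcal Z)\times\mathbb R$.

At the equilibrium, (5) gives the linearization $\mathsf D=DF_0(0)$:
$$\mathsf D(q,\dot q)=\big(\dot q,\ (I+\varepsilon C)^{-1}(I-\kappa C)q\big).$$
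The quadratic part of $\mathcal E_0$ is
$$\mathcal E^{(2)}(q,\dot q)=\tfrac12\langle(I+\varepsilon C)\dot q,\dot q\rangle-\tfrac12\langle(I-\kappa C)q,q\rangle .$$
By Lemma 3, the spectrum of $\mathsf D$ lies in $\{\pm\Lambda(c):c\in[-1,1]\}$, where
$$\Lambda(c)=\Big(\frac{1-\kappa c}{1+\varepsilon c}\Big)^{1/2}.$$
So there is a hyperbolic splitting $\mathcal Z=\mathcal Z^s\oplus\mathcal Z^u$.

The function $\Lambda$ is decreasing. Since $\varepsilon>\kappa$, we have $(\log\Lambda)''>0$ for small $\sigma$, so $\Lambda$ is strictly convex. Put
$$\lambda=\Lambda(\tfrac12)=1-12\sigma+O(\sigma^2).$$
By convexity and $\Lambda(0)=1$, we can choose $\lambda_*$ with
$$0<2\lambda-1<\lambda_*<\Lambda(1). \tag{9}$$
The decay rates of $e^{t\mathsf D}$ on $\mathcal Z^s$ and of $e^{-t\mathsf D}$ on $\mathcal Z^u$ exceed $\lambda_*$.

## 4. The homoclinic orbit acquires a slow tail

By (8) and the implicit function theorem, for small $\delta$ there are $\gamma_\delta\in\gamma_0+H^1(\mathbb R;\mathcal Z)$ and $\mu\in\mathbb R$, smooth in $\delta$, such that
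$$\dot\gamma_\delta=F_\delta(\gamma_\delta)+\mu N,\qquad \theta(\gamma_\delta(0))=\pi.$$
The energy is zero at both ends, so
$$\mu\int D\mathcal E_\delta(\gamma_\delta)N\,dt=0. \tag{10}$$
The integral is close to $\|\chi_0\|^2\int\omega N_0>0$. Hence $\mu=0$, and $\gamma_\delta$ is an orbit from $0$ to $z_\infty$.

The two tails of $\gamma_\delta$ lie on the local stable and unstable manifolds. The Lyapunov–Perron construction of these manifolds is a contraction in the norm with weight $e^{\lambda_*|t|}$, and it is smooth in parameters. Therefore
$$\|\gamma_\delta(t)-\gamma_0(t)-\delta\gamma_1(t)\|\le C_\sigma\delta^2e^{-\lambda_*|t|},\qquad \gamma_1:=\partial_\delta\gamma_\delta|_{\delta=0}. \tag{11}$$

**Proposition 6.** *For sufficiently small $\sigma>0$ there are real numbers $w^\pm$ with $w^+w^->0$ such that*
$$\gamma_1(t)=w^\pm e^{-\lambda|t|}(\chi_1,\mp\lambda\chi_1)+O(|t|e^{-|t|})\qquad\text{as }t\to\pm\infty .$$

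*Proof.* **The forcing.** Write $\gamma_1=(q_1,\dot q_1)$. Then $\mathcal Lq_1=-h$, where $h$ is the first variation of $\int\partial_\delta\mathcal A_\delta|_{\delta=0}\,dt$ along $\gamma_0$. We have $\rho=1+O(\delta^2)$ and
$$U=f(b)\cdot(X-b)-\tfrac32\delta\sum_j\nu_jf_j(b)(X_j-b_j)^2+O(\delta^2).$$
So, up to a constant, $\partial_\delta\mathcal A_\delta|_{\delta=0}$ equals
$$\int_B\Big(A\dot Y\cdot DV(Y)\dot Y+Gf(Ga)\cdot V(Y)-\tfrac32\sum_j\nu_jf_j(Ga)(GY)_j^2+\tilde f(a)\cdot Y\Big)da, \tag{12}$$
where $\tilde f$ is a polynomial field of degree at most two.

The integrand has degree at most three in $(a,Y,\dot Y)$. Hence $\langle h(t),\chi\rangle$ is the integral of $J\nabla\chi$ against a polynomial field of degree at most two. Thus $\Delta h(t)$ is affine, and $h(t)\in\mathbb R\chi_0\oplus\mathcal H_1$.

The coefficients of $h$ are smooth functions of $(\sigma,\theta_*,\omega)$. They vanish at the equilibrium, because the equilibrium does not depend on $\delta$. Hence $h=O(e^{-|t|})$, uniformly in $\sigma$. By Lemmas 3 and 4,
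$$q_1=u_0(t)\chi_0+u_1(t)\chi_1+u_2(t)\chi_2.$$

**A Melnikov integral.** We compute $\int\omega\langle h,\chi_1\rangle\,dt$ at $\sigma=0$, where $A=G=I$ and $f(a)=(2,2)-a$. This is the variation of the time integral of (12) at $Y=Ra$ in the direction $\omega R\xi$, with $\xi=J\nabla\chi_1$.

The variation of $\frac12|Y|^2$ is $\omega\,a\cdot\xi$. The first term of (12) is $-(k\cdot\dot Y)(Y\cdot\dot Y)$, and $Y\cdot\dot Y=0$ on the orbit. Its variation is therefore $-\omega\dot\omega\,(k\cdot JRa)(a\cdot\xi)$. Now use $\omega\,dt=d\theta$ and $\dot\omega=\sin\theta$. The four terms of (12) contribute $a\cdot\xi$ times, respectively,
$$\pi\,k\cdot a,\qquad -2\pi\,k\cdot f(a),\qquad -3\pi\,\nu\cdot f(a),\qquad 0.$$
Here $a\cdot\xi=-a_1(1-|a|^2)$, which has mean zero. So
$$\int\omega\langle h,\chi_1\rangle\,dt=-3\pi(k_1+\nu_1)\int_Ba_1^2(1-|a|^2)\,da=-\frac{\pi^2}{4}(k_1+\nu_1)\ne0 .$$

On $\mathcal H_1$ the operator $m_1C^2+m_2S^2$ is scalar. By (7), the functions $U_i=\sigma^2u_i$, $i=1,2$, converge in $H^1(\mathbb R)$ as $\sigma\to0$, and $U_1\to c\,\omega$ with $c\ne0$.

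**The tails.** Put $\lambda_1=\lambda$ and $\lambda_2=\Lambda(-\frac12)>1$. For $\mathbf U=(U_1,U_2)$, the equation $\mathcal Lq_1=-h$ gives, uniformly in $\sigma$,
$$\ddot U_i-\lambda_i^2U_i=O\big(e^{-|t|}(|\mathbf U|+|\dot{\mathbf U}|)\big)+O(\sigma^2e^{-|t|}).$$
Since $\mathbf U$ solves a linear ODE with convergent coefficients, it also converges in $C^2_{\rm loc}$. Variation of constants on $|t|\ge t_0$, with $t_0$ large and independent of $\sigma$, gives $|\mathbf U|+|\dot{\mathbf U}|\le Ce^{-3|t|/4}$ uniformly in $\sigma$. Thus
$$\ddot U_i-\lambda_i^2U_i=O(e^{-7|t|/4})+O(\sigma^2e^{-|t|}). \tag{13}$$

For fixed $\sigma$, this shows that $(U_2,\dot U_2)=O(e^{-|t|})$. Likewise $\ddot u_0-u_0=O(e^{-|t|})$, so $(u_0,\dot u_0)=O(|t|e^{-|t|})$ at infinity. Since $\lambda<1$, it also shows that
$$(U_1,\dot U_1)=W^+e^{-\lambda t}(1,-\lambda)+O(e^{-t})\qquad\text{as }t\to+\infty,$$
where
$$2\lambda W^+=\lambda U_1(0)-\dot U_1(0)-\int_0^\infty e^{\lambda t}(\ddot U_1-\lambda^2U_1)\,dt .$$

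Let $\sigma\to0$ in this formula. The last term of (13) contributes $O(\sigma^2/(1-\lambda))=O(\sigma)$. Dominated convergence applies to the other term. The limit is the same formula for $c\,\omega$ with $\lambda=1$. Since $\omega\sim4e^{-|t|}$, we get $W^+\to4c$. The same argument at $-\infty$ gives $W^-\to4c$. Take $w^\pm=\sigma^{-2}W^\pm$. ∎

**From now on $\sigma$ is fixed and $\delta\to0^+$.** Define $T\to\infty$ by
$$\delta=e^{-(1-\lambda)T}.$$
At time $T$ the slow tail and the pendulum's tail have comparable size. By (9), $\delta^2e^{-\lambda_*T}=o(e^{-T})$. So (11) and Proposition 6 give
$$\begin{aligned}
e^T(\gamma_\delta(T)-z_\infty)&\to v^+:=-4(\chi_0,-\chi_0)+w^+(\chi_1,-\lambda\chi_1)\in\mathcal Z^s,\\
e^T\gamma_\delta(-T)&\to v^-:=4(\chi_0,\chi_0)+w^-(\chi_1,\lambda\chi_1)\in\mathcal Z^u .
\end{aligned} \tag{14}$$

The energy of the linear orbit that joins these two tails with delay $\tau$ is
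$$H(\tau):=\mathcal E^{(2)}(v^++e^{-\tau\mathsf D}v^-)=32\|\chi_0\|^2e^{-\tau}-2\lambda^2(1+\tfrac\varepsilon2)\|\chi_1\|^2w^+w^-e^{-\lambda\tau}.$$
Because $w^+w^->0$ and $\lambda<1$, the function $H$ has exactly one critical point. It decreases from $+\infty$ to a negative minimum and then increases to $0$. Fix $H_*\in(\min H,0)$. Then $H(\tau)=H_*$ has **two simple roots** $\tau^0<\tau^1$.

## 5. The horseshoe

### 5.1. One excursion

Let $x\in\mathcal Z^s$ and $y\in\mathcal Z^u$ range over large fixed balls, and put
$$\psi(t)=\mathbf 1_{t\ge-T}\,e^{(t+T)\mathsf D}x+\mathbf 1_{t\le T}\,e^{(t-T)\mathsf D}y .$$
This function is bounded in $L^2\cap L^\infty$, uniformly in $T$. We seek $z=\gamma_\delta+e^{-T}(\psi+r)$, with $r\in H^1(\mathbb R;\mathcal Z)$, such that
$$\dot z=F_\delta(z)+e^{-T}\mu N\quad(t\ne\pm T),\qquad \theta(z(0))=\pi .$$
This says that the image of $(r,\mu)$ under (8) is $(\mathcal N,-\theta(\psi(0)))$, where
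$$\mathcal N=\int_0^1\Big[DF_\delta\big(\gamma_\delta+se^{-T}(\psi+r)\big)-DF_0(\gamma_0)\Big]ds\,(\psi+r)+\big(DF_0(\gamma_0)-\mathsf D\big)\psi .$$

On bounded sets of $(r,x,y)$, the bracket is $O(\delta+e^{-T})$ uniformly in $t$. The last term is $O(e^{-|t|}\|\psi(t)\|)$, which tends to zero in $L^2$. Also $\psi(0)\to0$. The same bounds hold for first derivatives in $(r,x,y)$.

The contraction principle therefore gives a solution $(r,\mu)$ that tends to zero in $C^1$ as a function of $(x,y)$. Let $z[x,y]$ be the restriction of $z$ to $[-T,T]$. By (14),
$$e^Tz[x,y](-T)=v^-+x+o(1),\qquad e^T\big(z[x,y](T)-z_\infty\big)=v^++y+o(1), \tag{15}$$
with errors that are small in $C^1$.

### 5.2. Matching the excursions

Let $\phi_\delta^\tau$ be the flow of (4). On bounded sets of $(\tau,\zeta)$ we have, in $C^1$,
$$e^T\phi^\tau_\delta(e^{-T}\zeta)\to e^{\tau\mathsf D}\zeta,\qquad e^{2T}\mathcal E_\delta(e^{-T}\zeta)\to\mathcal E^{(2)}(\zeta).$$
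For $j\in\mathbb Z$, put $z_j=z[x_j,y_j]$ and impose
$$z_{j+1}(-T)=\phi_\delta^{\tau_j}\big(z_j(T)-z_\infty\big),\qquad \mathcal E_\delta(z_j(T))=e^{-2T}H_* . \tag{16}$$

Group the unknowns as $\zeta_j=(x_{j+1},y_j,\tau_j)$. By (15), after rescaling, (16) has the form
$$\mathcal G(\zeta_j)=\mathcal R_\delta(\zeta_{j-1},\zeta_j,\zeta_{j+1}),$$
where $\mathcal R_\delta\to0$ in $C^1$ and
$$\mathcal G(x,y,\tau)=\big(v^-+x-e^{\tau\mathsf D}(v^++y),\ \ \mathcal E^{(2)}(v^++y)-H_*\big).$$
The first component of $\mathcal G$ vanishes exactly when $x=e^{\tau\mathsf D}v^+$ and $y=e^{-\tau\mathsf D}v^-$. The second then equals $H(\tau)-H_*$. So $\mathcal G$ has two zeros $\zeta^0,\zeta^1$, and $D\mathcal G$ is invertible at both.

Fix small disjoint closed balls around $\zeta^0$ and $\zeta^1$, with disjoint $\tau$-ranges. For $\alpha\in\{0,1\}^{\mathbb Z}$, consider the map
$$\zeta_j\mapsto\zeta_j-D\mathcal G(\zeta^{\alpha_j})^{-1}\big(\mathcal G(\zeta_j)-\mathcal R_\delta(\zeta_{j-1},\zeta_j,\zeta_{j+1})\big).$$
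For small $\delta$, independent of $\alpha$, this is a $\frac12$-contraction of the corresponding product of balls in the supremum norm. Let $\zeta(\alpha)$ be its fixed point.

By uniqueness, $\alpha\mapsto\zeta(\alpha)$ commutes with the shift. The coupling is between nearest neighbours, so if $\alpha$ and $\alpha'$ agree for $|j|\le n$, then $\|\zeta_0(\alpha)-\zeta_0(\alpha')\|=O(2^{-n})$. Thus each $\zeta_j$ is continuous in $\alpha$.

By (16), each $z_j$ has the same energy at its two ends. As in (10), its multiplier $\mu$ vanishes. Modulo $z_\infty$, the pieces therefore join into a complete orbit $z_\alpha$ of (4). (If $\tau_j<0$, consecutive pieces overlap and agree.) The centres of the pieces occur at times
$$t_0=0,\qquad t_{j+1}-t_j=2T+\tau_j(\alpha).$$

For $|t-t_j|\le T+O(1)$, the orbit is uniformly $o(1)$-close to $\gamma_0(t-t_j)$ modulo $z_\infty$. Hence $\theta\equiv\pi\pmod{2\pi}$ exactly at the times $t_j$. The gaps between these times determine $\alpha$.

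It follows that $(\alpha,t)\mapsto z_\alpha(t)$ induces a continuous, flow-equivariant injection of the suspension with roof $2T+\tau_0(\alpha)$ into $\mathcal Z/\mathbb Zz_\infty$. The suspension is compact, so this map is a homeomorphism onto its image.

## 6. Smoothness

So far $Y$ is only of class $H^4$. We now show that all its derivatives are bounded, for a range of $\delta$ that does not depend on the order of the derivative.

**Lemma 7.** *Let $\mathsf B(t)$ be a bounded continuous family of operators on a Hilbert space, and suppose that $\partial_t-\mathsf B:H^1\to L^2$ is invertible. There are $\ell,\epsilon_0>0$, depending only on the norms of $\mathsf B$ and of this inverse, with the following property. If a continuous family $\tilde{\mathsf B}$ is within $\epsilon_0$ of some translate of $\mathsf B$ on each interval of length $2\ell$, then $\partial_t-\tilde{\mathsf B}:C_b^1\to C_b$ is invertible, with a uniform bound.*

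*Proof.* Let $I_j=[(j-1)\ell,(j+1)\ell]$. Choose smooth functions $\varphi_j$ supported in $I_j$, with $\sum\varphi_j^2=1$ and $\dot\varphi_j=O(1/\ell)$. Let $D=\partial_t-\tilde{\mathsf B}$, and let $D_j$ be the translate of $\partial_t-\mathsf B$ associated with $I_j$. For $\mathcal P=\sum\varphi_jD_j^{-1}\varphi_j$ we have
$$D\mathcal P-I=\sum\big(\dot\varphi_j+\varphi_j(D-D_j)\big)D_j^{-1}\varphi_j,\qquad \mathcal PD-I=\sum\varphi_jD_j^{-1}\big((D-D_j)\varphi_j-\dot\varphi_j\big).$$
These operators have size $O(\ell^{-1}+\epsilon_0)$ in the norms $\sup_j\|\cdot\|_{L^2(I_j)}$ and $\sup_j\|\cdot\|_{H^1(I_j)}$, respectively. So $D$ is invertible between these spaces. For a right side in $C_b$ the solution is bounded, and the equation puts it in $C^1_b$. ∎

Let $z$ be $\gamma_\delta$ or one of the orbits $z_\alpha$, and let $Y$ be the corresponding Lagrangian flow. On every interval of fixed length, $z$ is $o(1)$-close to a translate of $\gamma_0$ modulo $z_\infty$. This holds uniformly in the interval and in the orbit. So Lemma 7 applies along $z$ to the $\perp$ part of the linearized equation. It also applies to the scalar operators $\mathcal L_\xi$, written as first-order systems.

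**Step 1: interior and tangential derivatives.** Let $Z_1,\dots,Z_n$ be smooth divergence-free fields on $B$, tangent to $\partial B$. For small $s\in\mathbb R^n$, let $\eta_s$ be the composition of their flows for times $s_1,\dots,s_n$. Then $Y\circ\eta_s$ solves (3) with $a$ replaced by $\eta_s(a)$ in $W$. As in §2.2, this is an ODE $\dot z=F_{\delta,s}(z)$ that is smooth in $s$.

The angle of the relabelled solution is
$$\theta_s(t)=\arg\int_BY(t,a)\,\overline{\eta_s^{-1}(a)}\,da .$$
No derivative in $s$ falls on $Y$. So $s\mapsto\theta_s-\theta_0$ is smooth with values in $C_b^1(\mathbb R)$.

Regard $\theta_s$ as given. The remaining coordinates $z^\perp_s=(\chi_s,\dot\chi_s)$ solve
$$\dot z^\perp=F^\perp_{\delta,s}(\theta_s,\dot\theta_s,z^\perp). \tag{17}$$
At $s=0$, the linearization of (17) in $z^\perp$ is uniformly invertible, by §3.3 and Lemma 7. Hence there is a radius $r_0>0$, independent of $\delta$ and of the $Z_i$, such that for small $s$ equation (17) has exactly one solution within distance $r_0$ of $z_0^\perp$ in $C_b$. This solution is smooth in $s$.

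It remains to identify this solution with $z_s^\perp$. We have
$$Y\circ\eta_s-R(\theta_0)=(Y-R(\theta_0))\circ\eta_s+R(\theta_0)(\eta_s-\mathrm{id}).$$
For small $s$, composition with $\eta_s$ has norm at most $2$ on $H^4$. This identity and its time derivative give $\|z^\perp_s\|_{C_b}\le o(1)+O(|s|)$, where $o(1)$ refers to $\delta\to0$ and does not depend on the $Z_i$. So $z^\perp_s$ lies in the uniqueness ball.

Thus $s\mapsto Y\circ\eta_s$ is smooth into $C_b^1(\mathbb R;H^4)$. By the ODE it is smooth into $C_b^m(\mathbb R;H^4)$ for every $m$. Differentiating at $s=0$ gives
$$Z_1\cdots Z_nY\in C^m_b(\mathbb R;H^4)\qquad\text{for all }m,n. \tag{18}$$
Near any interior point we may take each $Z_i$ to be $\partial_1$ or $\partial_2$. This bounds all derivatives of $Y$ on $|a|\le\frac34$. We may also take $Z_i=\partial_\varphi$.

**Step 2: normal derivatives.** Work on the annulus $\frac12\le r\le1$. Area preservation gives
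$$Y_r=\beta\,Y_\varphi-r\,\frac{JY_\varphi}{|Y_\varphi|^2}$$
for a scalar function $\beta$. Insert this in (3), which reads $W_r\cdot Y_\varphi=W_\varphi\cdot Y_r$. At each point $a$ we obtain a linear ODE
$$c_2\ddot\beta+c_1\dot\beta+c_0\beta=c_3. \tag{19}$$
The $c_i$ are smooth functions of $a$ and of $\partial_t^mY$, $\partial_t^mY_\varphi$ for $m\le2$. They involve no radial derivative of $Y$.

For $\delta=0$ and $Y=R(\theta_*)a$, the left side of (19) is
$$\partial_t\big((AY_\varphi\cdot Y_\varphi)\dot\beta\big)+(KJa\cdot Y_\varphi)\beta=-r^2\mathcal L_{Ja/r}\,\beta .$$
By Lemmas 4 and 7, for small $\delta$ the left side of (19) is an isomorphism $C_b^2(\mathbb R)\to C_b(\mathbb R)$, uniformly in $a$.

Call a function *$n$-regular* if all its derivatives $\partial_t^m\partial_\varphi^j$ are $C^n$ maps from the annulus to $C_b(\mathbb R)$. By (18) and Sobolev embedding, $Y$ is $2$-regular. Suppose that $Y$ is $n$-regular. Then so are the $c_i$. Inverting (19), and then its successive derivatives in $t$ and $\varphi$, shows that $\beta$ is $n$-regular. Hence $Y_r$ and $Y_\varphi$ are $n$-regular, and $Y$ is $(n+1)$-regular. By induction, every derivative of $Y$ is bounded on $\mathbb R\times B$.

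**Proof of Theorems 1 and 2.** Apply these bounds to an orbit $z_\alpha$ that is dense in the suspension. They pass to its closure, so the invariant set of §5 is bounded in every $C^k$. By interpolation, the $H^4$ and $C^\infty$ topologies agree on it.

By §2.1, each orbit gives a global smooth solution of the Eulerian equations. The map from $(Y,\dot Y)$ to the Eulerian state is continuous in $C^\infty$ and injective. The image of the invariant set is therefore a smooth horseshoe. Its entropy is at least
$$\frac{\log2}{2T+\max_\alpha\tau_0(\alpha)}>0.$$

The orbit $\gamma_\delta$ converges exponentially in $H^4$ to $0$ and to $z_\infty$, and both points represent the steady state $Y=\mathrm{id}$. Interpolation with the uniform bounds gives exponential convergence in every $C^k$. ∎
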